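\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\bH}{\mathbf H}
\newcommand{\tU}{\widetilde U}
\let\div\relax
\DeclareMathOperator{\div}{div}

\title[The Sobolev threshold for a relativistic liquid body]{On the Sobolev threshold for the relativistic Euler equations for a liquid body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the free boundary problem for a relativistic liquid in a given smooth spacetime is locally well-posed, with continuous dependence, when the fluid variables and the boundary are in $H^s$, where $s>3$ and $s-1/2\notin\mathbb N$. The equation of state may be any causal one and may involve the entropy. The exponent $3$ cannot be lowered: for $5/2<s<3$ there is norm inflation although the Taylor sign condition holds. We obtain the corresponding results for Newtonian liquids as well.
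\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a smooth Lorentz metric on $\R^{1+3}$ whose slices $t=\mathrm{const}$ are spacelike, and let $\nabla^g$ be its connection. A perfect fluid on this background has a pressure $p$, an entropy $S$ and a future-directed velocity $u$ with $g(u,u)=-1$. They satisfy
\begin{equation}\label{euler}
\nabla^g_u\rho+(\rho+p)\div_g u=0,\qquad
(\rho+p)\nabla^g_uu+\nabla^gp+(\nabla^g_up)u=0,\qquad \nabla^g_uS=0.
\end{equation}
The energy density $\rho=\rho(p,S)$ is a given smooth function on an open subset of $\R^2$. We assume only that
\begin{equation}\label{eos}
\rho+p>0,\qquad c_s^{-2}:=\pa\rho/\pa p\ge1 .
\end{equation}
Write $u=\gamma(1,v)$, $U=(p,v,S)$ and $D=\pa_t+v\cdot\nabla$. Throughout, $\nabla$ denotes spatial and $\pa$ spacetime coordinate derivatives. We call $(t,x,U)$ admissible if $(1,v)$ is timelike at $(t,x)$ and $\rho(p,S)$ is defined. The fluid fills a bounded region $\Omega_t$, and on $\Lambda=\bigcup_t\{t\}\times\pa\Omega_t$ we require
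\begin{equation}\label{bc}
p=0,\qquad D\ \text{is tangent to }\Lambda .
\end{equation}
Since \eqref{eos} holds up to the boundary, the fluid is a liquid.

To describe $\Omega_t$, take any smooth bounded open set $\Omega\subset\R^3$, with boundary $\Gamma$ and outer unit normal $\nu$. In a collar of $\Gamma$ write $x=y+z\nu(y)$, where $y\in\Gamma$ and $|z|<z_0$. Let $\chi(z)$ be a cutoff which equals $1$ for $|z|\le z_0/4$, is supported in $|z|<3z_0/4$, and satisfies $|\chi'|\le3/z_0$. A function $\eta$ on $\Gamma$ with $|\eta|\le z_0/4$ determines the map $\Phi_\eta(y,z)=(y,z+\chi(z)\eta(y))$, and $\Phi_\eta(\Omega)$ is bounded by the surface $z=\eta$. Every bounded $C^2$ domain arises in this way from some $\Omega$, with $|\eta|\le z_0/8$. The state of the fluid and its norm are
\[
V=(\eta,\tU),\quad \tU=U\circ\Phi_\eta,\qquad \|V\|_s=\|\eta\|_{H^s(\Gamma)}+\|\tU\|_{H^s(\Omega)},
\]
and $\bH^s$ is the corresponding space. By a \emph{solution} we mean a $V$ which is Lipschitz in time and space, has $|\eta|\le z_0/4$, takes admissible values up to the boundary, and satisfies \eqref{euler} and \eqref{bc} almost everywhere. The Taylor sign condition is
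\begin{equation}\label{taylor}
a:=-\pa_zp\,|_{z=\eta}\ge c_0>0 .
\end{equation}
The equations express $D^jp$ through spatial derivatives of $U$ of order at most $j$. Let $\cC_j(V)$ be the boundary trace of this expression. Data in $\bH^s$ are \emph{compatible} if $\cC_j(V)=0$ for $0\le j<s-1/2$. Smooth data are called compatible if this holds for all $j$.

\begin{theorem}\label{main}
Let $s>3$, $s-1/2\notin\mathbb N$, let $R,c_0>0$, and let $\mathcal K$ be a compact set of pairs $(x,U)$ admissible at $t=0$. Let $\mathcal I$ be the set of compatible $V_0\in\bH^s$ which satisfy $\|V_0\|_s\le R$, $|\eta_0|\le z_0/8$ and \eqref{taylor}, and for which the graph of $U_0$ lies in $\mathcal K$. There are $T,C>0$ such that the following hold.
\begin{enumerate}
\item Each $V_0\in\mathcal I$ is the initial value of a solution $V\in C([0,T];\bH^s)$ with $\|V(t)\|_s\le C$ and $a\ge c_0/2$.
\item This solution is unique in the Lipschitz class. If $V'$ is any solution on $[0,T']$, $T'\le T$, then $\|V(t)-V'(t)\|_0\le C'\|V_0-V'(0)\|_0$, where $C'$ depends also on the Lipschitz norm and the range of $V'$.
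\item The map $V_0\mapsto V$ is continuous from $\mathcal I\subset\bH^s$ to $C([0,T];\bH^s)$.
\end{enumerate}
\end{theorem}

The lower bound on $s$ is sharp up to the endpoint.

\begin{theorem}\label{ill}
For every equation of state \eqref{eos} defined near a point $(0,S_0)$, there are a static metric and a smooth static solution $V^0$, with $a=1$, having the following property. Given $5/2<s<3$ and $R\ge1$, there are smooth compatible data $V_0$ of constant entropy, with $\|V_0-V^0\|_s\le1/R$, for which no solution on $[0,1/R]$ satisfies $\sup_t\|V(t)\|_s\le R$.
\end{theorem}

Ginsberg and Lindblad \cite{GL} proved existence in $H^r$ for integers $r\ge10$, when the fluid is barotropic, $c_s$ is close to $1$ and the body is diffeomorphic to a ball. For smooth metrics, Theorem \ref{main} removes these three restrictions, lowers the regularity and adds continuous dependence. (The metric in \cite{GL} need only be finitely differentiable.) A priori bounds were found earlier in \cite{O17,Gi}. Existence was obtained by Trakhinin \cite{Tr} with a loss of derivatives, by Oliynyk \cite{O19} for barotropic fluids with $c_s<1$ and a smooth initial boundary, and by Miao, Shahshahani and Wu \cite{MSW} in Minkowski space. The coupling to Einstein's equations, which we do not consider, is treated at high regularity in \cite{MS,HHM}. The closest result at low regularity is the Newtonian theorem of Luo and Zhang \cite{LZ}, discussed in Section \ref{newton}.

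We make no claim for $s=3$. We also leave out half-integer $s$, where the last compatibility condition is not a trace condition. The rest of this section describes the method.

\subsection{The equations as a symmetric system}
Regard $u$ as a function of $(t,x,v)$ and put $\ell_i=\pa\log\gamma/\pa v^i$. The vectors $J_i=\pa u/\pa v^i=\gamma(\pa_i+\ell_iD)$ form a basis of $u^\perp$. Pair the second equation of \eqref{euler} with $J_i$ and divide all equations by $\gamma$. This gives
\begin{equation}\label{sys}
A(t,x,U)DU+\cL U=F(t,x,U),\qquad \cL(p,v,S)=(\div v,\nabla p,0),
\end{equation}
where $A$ is the symmetric matrix of the quadratic form
\[
(q,w,\sigma)\mapsto \frac{q^2}{c_s^2(\rho+p)}+2q\,\ell\cdot w+(\rho+p)\,g(Jw,Jw)+\sigma^2 .
\]
The projection of $\nabla^gt$ onto $u^\perp$ has squared length $g^{00}+\gamma^2<\gamma^2$, and $dt(Jw)=\gamma\,\ell\cdot w$. Hence $(\ell\cdot w)^2<g(Jw,Jw)$ for $w\neq0$, and $A$ is positive definite by \eqref{eos}.

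This is the only structure used for Theorem \ref{main}. We modify $A$ and $F$ outside a neighborhood of the relevant compact set of admissible values, so that they are defined everywhere, $A$ is positive, and $A=I$, $F=0$ outside a compact set. The solutions we construct stay in the unmodified region.

\subsection{The energy estimate and the wave equation for the pressure}
As in Christodoulou and Lindblad \cite{CL}, the energy is built from the tangential components of Eulerian derivatives. Its growth is governed by $\int\|Da\|_{L^\infty}dt$. A bound for $Da$ at each fixed time requires $p\in H^{7/2+}$. However, $p$ solves a wave equation with a Dirichlet condition, so its normal derivative is half a derivative smoother in $L^2(\Lambda)$ than the trace theorem predicts. This is the hidden regularity of Lasiecka, Lions and Triggiani \cite{LLT}, which was used for relativistic liquids in \cite{MSW}. We apply it both to solutions and to differences of solutions, and interpolate to get $Da\in L^2_tL^\infty$ when $s>3$. Rough solutions are then obtained from smooth ones by the frequency envelope scheme of \cite{IT,IPTT}.

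\subsection{The resonance below $H^3$}
A sound wave of frequency $\la$ and size $K$ in $H^3$ can be focused on a spot of the boundary of width $\la^{-1}$. There $a$ oscillates at frequency $\la$ with amplitude $K/\la$. Surface waves of wave number $\la^2$ have frequency $\la$ and group velocity $\la^{-1}$, so they remain in the spot for a time independent of $\la$. Parametric resonance amplifies them by $e^{cKt}$. Yet the sound wave tends to zero in $H^s$ for $s<3$, however large $K$ is. The resonance is that of Faraday waves \cite{BU}; its effect on equations with rough coefficients goes back to \cite{CDS}. Here the oscillating coefficient is produced by the fluid itself.

\subsection{Comparison with the Newtonian case}\label{newton}
Consider $D\rho+\rho\div v=0$, $\rho Dv+\nabla p=-\rho\nabla\phi$, $DS=0$, with a given smooth potential $\phi$, $\rho>0$ and $\rho_p>0$. These equations have the form \eqref{sys} with $A=\operatorname{diag}(\rho_p/\rho,\rho I,1)$, and our proofs also give the following.

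\begin{theorem}\label{newt}
Theorem \ref{main} holds for Newtonian liquids. Theorem \ref{ill} holds for $\rho=1+p$ and a suitable static potential.
\end{theorem}

Luo and Zhang \cite{LZ} proved Hadamard well-posedness for isentropic Newtonian liquids with $v$ and the boundary in $H^s$, $s>3$. They assume in addition that the enthalpy is in $H^{s+1/2}$ and $\div v\in H^{s-1/2}$, in order to bound $Da$ pointwise. Theorem \ref{newt} shows that this extra half derivative is unnecessary, and that the threshold in the scale $\bH^s$ is $3$. It does not decide the optimal exponent in their scale. Incompressible liquids, by contrast, are well-posed for $s>5/2$ \cite{IPTT}.

\section{A priori bounds for smooth solutions}\label{apriori}

Put $Z=z-\eta(t,y)$. We identify $\Lambda$ with $[0,T]\times\Gamma$ through $\mathbf x(t,y)=(t,y+\eta\nu)$. On $\Lambda$ we then have $D=\pa_t+v^y\cdot\pa_y$, where $v^y$ is the $y$ component of $v$, and
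\begin{equation}\label{kin}
\pa_t\eta=v\cdot\nabla Z,\qquad \pa p=-a\,\pa Z .
\end{equation}
For a smooth solution on $[0,T]$, $T\le1$, with $a>0$, set
\[
\cB=\sup_{t\le T}\big(\|V\|_3+\|\eta\|_{C^2(\Gamma)}+\|1/a\|_{L^\infty}\big)+\int_0^T\|Da\|_{L^\infty(\Gamma)}\,dt .
\]

\begin{prop}\label{tame}
For every integer $k\ge4$,
\[
\sup_{t\le T}\|V(t)\|_k+\|a\|_{H^{k-1}([0,T]\times\Gamma)}\le C(k,\cB)\big(1+\|V(0)\|_k\big).
\]
\end{prop}

The proof occupies this section, and constants depend on $k$ and $\cB$. The domains $\Omega_t$ are uniformly Lipschitz, so the Sobolev, trace and Gagliardo--Nirenberg inequalities hold uniformly. In particular $\pa U(t)$ is bounded in $C^{1/2}$. By \eqref{kin}, all second derivatives of $\eta$ in $(t,y)$ are bounded. Define $\la=\la(t)\ge1$ by
\[
\la^{k-3}=1+\|U\|_{H^k(\Omega_t)}+\|\eta\|_{H^k(\Gamma)} .
\]
The Moser estimate for compositions gives $\la^{k-3}\sim1+\|V\|_k$. By interpolation, the $H^m$ norms of $U$ and $\eta$ are $O(\la^{m-3})$ for $3\le m\le k$.

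\subsection{The lowest-order energy estimate}
Write $dx=\kappa\,dy\,dz$ in the collar. For $W=(q,w,\sigma)$ let
\[
\cE[W]=\int_{\Omega_t}AW\cdot W\,dx+\int_\Gamma\frac{q^2}{a}\,\kappa\,dy .
\]
We have $W\cdot\cL W=\div(qw)$, and by \eqref{kin}
\[
-\int_{\Omega_t}\div(qw)\,dx=-\int_\Gamma q\,w\cdot\nabla Z\,\kappa\,dy=\int_\Gamma\frac qa\,w\cdot\nabla p\ \kappa\,dy .
\]
Since $D$ is tangent to $\Lambda$, it follows that
\begin{equation}\label{basic}
\frac{d\cE}{dt}\lesssim(1+\|Da\|_{L^\infty})\cE+\cE^{1/2}\big(\|ADW+\cL W\|_{L^2(\Omega_t)}+\|Dq+w\cdot\nabla p\|_{L^2(\Gamma)}\big).
\end{equation}

\subsection{The equations for the vorticity and the pressure}
Let $\cP_m$ stand for a finite sum of terms
\[
f(t,x,U,\pa U)\,\pa^{i_1}U\cdots\pa^{i_n}U,\qquad i_l\ge2,\quad \textstyle\sum(i_l-1)\le m-1,\quad n\ge0,
\]
with $f$ smooth. Eliminating time derivatives by \eqref{sys} preserves this class. The Gagliardo--Nirenberg inequality and the trace embedding $H^1(\Omega_t)\subset L^4(\Gamma)$ therefore give
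\begin{equation}\label{moser}
\|\cP_m\|_{L^2(\Omega_t)}\lesssim\la^{m-3}\quad(3\le m\le k),\qquad \|\pa^iU\|_{L^4(\Gamma)}\lesssim\la^{i-2}\quad(2\le i\le k-1).
\end{equation}

Let $\omega$ collect the quantities $(A\pa_iU)_{v^j}-(A\pa_jU)_{v^i}$ and $(A\pa_iU)_S$ for $1\le i,j\le3$. Since $D(A\pa_iU)=-\pa_i\cL U+\cP_1$, we get $D\omega=\cP_1$, and hence
\begin{equation}\label{vort}
D\pa^{k-1}\omega=\cP_k .
\end{equation}

Let $b^{00},b^{0i},b^{ij}$ be the $(p,v)$ entries of $A^{-1}$, and let $D'=D+b^{0i}\pa_i$. Then $D'p=-b^{00}\div v+(A^{-1}F)_p$ and $D'\div v=-b^{ij}\pa_i\pa_jp+\cP_1$. Thus
\begin{equation}\label{wave}
G^{\mu\nu}\pa_\mu\pa_\nu\,\pa^{m-1}p=\cP_m\quad(m\ge1),\qquad
G(\xi,\xi)=b^{00}b^{ij}\xi_i\xi_j-(\xi_0+v^i\xi_i+b^{0i}\xi_i)^2 .
\end{equation}
On $\Lambda$ we have $G(dZ,dZ)\gtrsim1$, because $DZ=0$ there and $A^{-1}$ is positive.

\begin{lemma}\label{rellich}
Let $\psi$ be a smooth one-form on the fluid region and $\psi^\top$ its pullback to $\Lambda$. On any time interval $\mathcal J\subset[0,T]$,
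\[
\int_{\mathcal J}\|\psi\|^2_{L^2(\Gamma)}\lesssim\int_{\mathcal J}\|\psi^\top\|_{L^2(\Gamma)}^2+\sup_{\mathcal J}\big\|\,|\psi|+|d\psi|+|G^{\mu\nu}\pa_\mu\psi_\nu|\,\big\|^2_{L^2(\Omega_t)} .
\]
\end{lemma}
\begin{proof}
Let $X=\chi\pa_z$. The divergence of $G^{\mu\nu}\psi_\nu\,\psi(X)-\frac12X^\mu G(\psi,\psi)$ is bounded by a multiple of $|\psi|(|\psi|+|d\psi|+|G^{\mu\nu}\pa_\mu\psi_\nu|)$. Its contraction with $dZ$ on $\Lambda$ is a quadratic form in $\psi$ whose value at $\psi=dZ$ is $\frac12G(dZ,dZ)$. This form is therefore at least $c|\psi|^2-C|\psi^\top|^2$. Apply the divergence theorem.
\end{proof}

\subsection{The pointwise estimate for the full derivative}
Let $T_0=\pa_t$, and let $T_1,T_2,\dots$ be finitely many smooth vector fields spanning $T\Gamma$. Consider the fields
\[
X_i=\chi(z)\big(T_i+(T_i\eta)\pa_z\big),\qquad(1-\chi)\pa_\mu,\qquad D .
\]
They are tangent to $\Lambda$ and have bounded Lipschitz norms. If $I$ is a list of $m$ of these fields, let $f_I$ be the tensor $\pa^mf$ evaluated on them. No derivatives fall on their coefficients.

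\begin{lemma}\label{pointwise}
We have $|\pa^kU|\lesssim\sum_{|I|=k}|U_I|+|\pa^{k-1}\omega|+|\cP_{k-1}|$.
\end{lemma}
\begin{proof}
Apply $\pa^{k-1}$ to \eqref{sys} and to $\omega$. Up to $\cP_{k-1}$, the results are linear expressions in the symmetric tensor $\Xi=\pa^kU$. All parameters range over a compact set, so it suffices to show that $\Xi=0$ if these expressions and all the $\Xi_I$ vanish.

At each point the fields span either $\R^4$, and then we are done, or the hyperplane $\ker dZ$, which then contains $D$. In the second case, suppose that $\Xi$ vanishes whenever at most $j$ of its arguments lie outside $\ker dZ$. This is true for $j=0$. Fix $k-1$ arguments, at most $j$ of them outside $\ker dZ$. In the last argument $\Xi$ then has the form $dZ\otimes e$. Since $DZ=0$, the equation gives $e_p=0$ and $e_v\cdot\nabla Z=0$. The vanishing of the expression for $\omega$ gives $(Ae)_v\parallel\nabla Z$ and $(Ae)_S=0$. Hence $Ae\cdot e=0$, so $e=0$, and we may replace $j$ by $j+1$.
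\end{proof}

\subsection{The estimates at the boundary}
Let $\eta_j=1+\sum_{|I|\le j}|T^I\eta|$. Let $\Theta_n$ be the sum of all products $\eta_{j_1}\eta_{j_2}\cdots$ with $j_l\ge2$ and $\sum(j_l-1)\le n$. Thus $\Theta_0$ and $\Theta_1$ are bounded. All norms in this subsection are on $\Gamma$. We claim that
\begin{gather}
\|\eta_j\|_{L^2}\lesssim\la^{j-3}\quad(3\le j\le k),\label{eta}\\
\|\Theta_n\|_{L^2}\lesssim\la^{n-2}\quad(2\le n\le k-1),\qquad\|\Theta_n\|_{L^4}\lesssim\la^{n-3/2}\quad(2\le n\le k-2).\label{Theta}
\end{gather}
By interpolation on $\Gamma$, \eqref{eta} implies $\|\eta_j\|_{L^4}\lesssim\la^{j-5/2}$ for $3\le j\le k-1$ and $\|\eta_j\|_{L^\infty}\lesssim\la^{j-2}$ for $2\le j\le k-2$. Putting all factors but the highest in $L^\infty$ gives \eqref{Theta}. This deduction uses no additional time derivatives, so we can prove \eqref{eta} by induction on the number of time derivatives. Applying $j-1$ fields to \eqref{kin} gives
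\[
|T^I\pa_t\eta|\lesssim\Theta_{j-1}+\sum_{l=2}^{j-1}|\pa^lv|\,\Theta_{j-1-l},
\]
with fewer time derivatives of $\eta$ on the right than on the left. By \eqref{moser} and \eqref{Theta} the right side is $O(\la^{j-3})$ in $L^2$. This proves the claim.

Suppose that $f=0$ on $\Lambda$, and let $I$ be a list of $m$ of the fields $X_i$. On $\Lambda$ we have $X_i=T_i\mathbf x$. The chain rule applied to $T^I(f\circ\mathbf x)=0$ gives
\begin{equation}\label{chain}
|f_I+\pa_zf\;T^I\eta|\lesssim|\pa f|\,\eta_{m-1}+\sum_{l=2}^{m-1}|\pa^lf|\,\Theta_{m-l}.
\end{equation}
On $\Lambda$ the remaining fields are bounded combinations of the $X_i$, so upper bounds for $f_I$ extend to all lists.

\subsubsection{The boundary norms of the pressure}
Take $f=p$ in \eqref{chain}. Use $L^4\times L^4$ for $l\le m-2$, and the inequality $\|\cdot\|_{L^2(\Gamma)}^2\lesssim\|\cdot\|_{L^2(\Omega_t)}\|\cdot\|_{H^1(\Omega_t)}$ for $l=m-1$. We obtain
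\begin{equation}\label{pI}
\|p_I\|_{L^2}\lesssim\la^{m-3}\quad(3\le|I|=m\le k),\qquad\|p_I-a\,T^I\eta\|_{L^2}\lesssim\la^{k-7/2}\quad(|I|=k).
\end{equation}
Put $P_m=\la^{m-3}+\|\pa^mp\|_{L^2}$. Apply Lemma \ref{rellich} to $\psi=\pa^mp(Y_1,\dots,Y_{m-1},\cdot)$, where each $Y_l$ is one of the $X_i$ or is $\chi\pa_z$. The interior terms are controlled by \eqref{wave} and \eqref{moser}. The lemma bounds the components of $\pa^mp$ with $j+1$ arguments equal to $\pa_z$ in terms of those with $j$ such arguments. Starting from \eqref{pI}, we find
\begin{equation}\label{hidden}
\|P_m\|_{L^2(\mathcal J)}\lesssim\sup_{\mathcal J}\la^{m-3},\qquad3\le m\le k,
\end{equation}
on every time interval $\mathcal J\subset[0,T]$.

\subsubsection{The higher order boundary condition}
Now take $f=Dp$, which also vanishes on $\Lambda$. There $\pa f=\pa_zf\,\pa Z$ and $\pa_zf=-Da+O(1)$. The Leibniz rule and \eqref{moser} give $\|\pa^lf\|_{L^2}\lesssim P_{l+1}$ for $2\le l\le k-1$. By interpolation,
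\[
\|\pa^lf\|_{L^4}\lesssim\la^{1/2}P_{l+1}+\la^{-1/2}P_{l+2},\qquad 2\le l\le k-2 .
\]
Inserting these bounds and \eqref{Theta} in \eqref{chain}, we get for $|I|=k$
\[
\|f_I\|_{L^2}\lesssim Q:=(1+\|Da\|_{L^\infty})\la^{k-3}+\sum_{m=3}^k\la^{k-m}P_m .
\]
On the other hand, the Leibniz rule gives
\[
|f_I-D(p_I)-v_I\cdot\nabla p|\lesssim|\pa^kp|+\sum_{i=2}^{k-1}|\pa^iv||\pa^{k+1-i}p| ,
\]
and the sum is $O(\la^{k-3})$ in $L^2$ by \eqref{moser}. Therefore
\begin{equation}\label{hbc}
\|D(p_I)+v_I\cdot\nabla p\|_{L^2}\lesssim Q .
\end{equation}

\subsection{Control of the $L^2$ norms}
Let
\[
E^2=1+\sum_{|I|=k}\cE[U_I]+\|\pa^{k-1}\omega\|_{L^2(\Omega_t)}^2 .
\]
Lemma \ref{pointwise} and \eqref{pI} give $E\lesssim\la^{k-3}\lesssim E+\la^{k-7/2}$, so $E\sim\la^{k-3}$. Because the fields are Lipschitz, $|ADU_I+\cL U_I|\lesssim|\cP_k|$. Now \eqref{basic}, \eqref{vort} and \eqref{hbc} give $E'\lesssim Q$. On an interval $\mathcal J=[t_0,t_1]$ we deduce from \eqref{hidden} that
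\[
\sup_{\mathcal J}E\le E(t_0)+C\Big(|\mathcal J|^{1/2}+\int_{\mathcal J}\|Da\|_{L^\infty}\Big)\sup_{\mathcal J}E .
\]
We can divide $[0,T]$ into $C(k,\cB)$ intervals on which the last term is absorbed. This bounds $\|V\|_k$.

Finally $a=-\nu\cdot(\nabla p)\circ\mathbf x$, so for $|I|\le k-1$ we have $|T^Ia|\lesssim1+\sum_{l=1}^{k-1}|\pa^{l+1}p|\,\Theta_{k-1-l}$. This is $O(P_k)$ in $L^2(\Gamma)$ by \eqref{moser} and \eqref{Theta}. With \eqref{hidden}, Proposition \ref{tame} follows. \qed

\section{Estimates for differences}

\subsection{The $L^2$ estimate}
An \emph{approximate solution} is a smooth $\bar V$ with $|\bar\eta|\le z_0/4$ and with $\bar p=0$ on its boundary $\bar\Lambda$. Its errors are
\[
f=A(\bar U)\bar D\bar U+\cL\bar U-F(\bar U),\qquad r=\bar D(z-\bar\eta)|_{\bar\Lambda}.
\]
On functions of $(t,y)$, $\bar D$ means $\pa_t+\bar v^y|_{\bar\Lambda}\cdot\pa_y$. The next estimate is a relative energy inequality in the sense of \cite{Da}. Related distance functionals appear in \cite{IPTT,LZ}.

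\begin{prop}\label{stab}
Let $V$ be a solution and $\bar V$ an approximate solution on $[0,T]$, $T\le1$, with $\bar a>0$. Suppose that $B$ bounds the Lipschitz norms of $V$ and $\bar V$, as well as $1/\bar a$, $\|\pa\bar U(t)\|_{C^{1/2}}$ and $\int_0^T\|\bar D\bar a\|_{L^\infty}$. Then
\[
\sup_t\|V-\bar V\|_0\le C(B)\Big(\|V(0)-\bar V(0)\|_0+\int_0^T\big(\|f\|_{L^2}+\|r\|_{L^2(\Gamma)}\big)dt\Big).
\]
\end{prop}
\begin{proof}
Extend $\bar U$ in the variable $z$ by $\bar U(\bar\eta+\xi)=2\bar U(\bar\eta)-\bar U(\bar\eta-\xi)$, $0\le\xi\le z_0/2$. The extension is $C^1$. The values of $(\bar U,\pa\bar U)$ at $\bar\eta\pm\xi$ differ by $O(\xi^{1/2})$, and hence so do those of $f$.

Put $\zeta=\eta-\bar\eta$, and $W=(q,w,\sigma)=U-\bar U$ on $\Omega_t$. With $\bar\kappa=\kappa(y,\bar\eta)$, let
\[
d^2=\int_{\Omega_t}A(U)W\cdot W\,dx+\int_\Gamma\bar a\,\zeta^2\,\bar\kappa\,dy .
\]
Since $\bar U$ is Lipschitz, $d\sim\|V-\bar V\|_0$, and $A(U)DW+\cL W=-f+O(|W|)$. The part of $\int|f||W|$ over $\bar\eta<z<\eta$ is bounded by a multiple of
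\[
\|f\|_{L^2}\,d+\int_\Gamma|\zeta|^{3/2}\big(|W|_{z=\eta}+|\zeta|\big)\,dy,
\]
where the norm of $f$ is taken over the domain of $\bar V$. At $z=\eta$ we have $p=0$ and $DZ=0$, so
\[
q=\bar a\zeta+O(|\zeta|^{3/2}),\qquad w\cdot\nabla Z=-(\pa_t+\bar v\cdot\nabla)Z=\bar D\zeta-r+O(|\zeta|).
\]
The main part of the flux $-2\int_\Gamma q\,w\cdot\nabla Z\,\kappa\,dy$ is thus $-2\int_\Gamma\bar a\zeta\bar D\zeta\,\bar\kappa\,dy$. It cancels against the derivative of the boundary term in $d^2$. We are left with
\[
(d^2)'\lesssim(1+\|\bar D\bar a\|_{L^\infty})d^2+(\|f\|_{L^2}+\|r\|_{L^2})d+\|\zeta\|_{L^2}^{3/2}\|W\|_{L^4(\pa\Omega_t)} .
\]
Since $W$ is Lipschitz, $\|W\|_{L^4(\pa\Omega_t)}^4\lesssim\int_{\Omega_t}|W|^3(|W|+|\nabla W|)\lesssim d^2$. The last term is therefore $O(d^2)$, and Gr\"onwall's inequality applies.
\end{proof}

\subsection{The estimate for the Taylor coefficient}
\begin{lemma}\label{diffa}
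Let $V_1,V_2$ be smooth solutions on $[0,T]$, $T\le1$, with $\cB\le B$. For every $\ve>0$,
\[
\|a_1-a_2\|_{L^2([0,T]\times\Gamma)}\le C(B,\ve)\sup_t\|V_1-V_2\|_{1+\ve}.
\]
\end{lemma}
\begin{proof}
Let $\zeta=\eta_1-\eta_2$ and $\Psi=\Phi_{\eta_2}\circ\Phi_{\eta_1}^{-1}$, regarded as a spacetime map. Then $|\pa\Psi-I|\lesssim|\zeta|+|\pa\zeta|$. We apply Lemma \ref{rellich}, for the first solution, to $\psi_\mu=\pa_\mu p_1-(\pa_\mu p_2)\circ\Psi$.

By \eqref{kin}, on $\Lambda_1$ we have $\psi(\pa_z)=a_2-a_1$ and $|\psi^\top|\lesssim|\zeta|+|\pa\zeta|$. Also by \eqref{kin}, the function $|\zeta|+|\pa\zeta|$ is bounded by $\|V_1-V_2\|_{1+\ve}$ in $L^{n}(\Gamma)$ for some $n>2$. By \eqref{sys}, $(\pa U)\circ\Phi_\eta$ is a smooth function of $(t,x,V,\nabla V)$. So $\psi$, and the difference of the right sides of \eqref{wave} for $m=1$, are $O(\|V_1-V_2\|_1)$ in $L^2$. The remaining terms in $d\psi$ and $G^{\mu\nu}\pa_\mu\psi_\nu$ are bounded by
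\[
\big(|U_1-U_2\circ\Psi|+|\zeta|+|\pa\zeta|\big)\,|\pa^2p_2|\circ\Psi .
\]
Here $(\pa^2p_2)\circ\Phi_{\eta_2}$ is bounded in $H^1(\Omega)$. It is therefore bounded in $L^4$, and in the collar it is bounded in $L^{n'}_yL^2_z$ for every finite $n'$. H\"older's inequality completes the proof.
\end{proof}

\section{Existence and continuous dependence for rough data}

We prove Theorem \ref{main}. Let $k=\lfloor s\rfloor+2$. For $V_0\in\mathcal I$, Proposition \ref{reg} provides smooth compatible data $V_{0,h}$, $h\ge h_0$, such that
\begin{equation}\label{data}
\|V_{0,h}-V_0\|_0\lesssim2^{-hs}\beta_h,\qquad\|V_{0,h}\|_k\lesssim2^{h(k-s)}\beta_h .
\end{equation}
Here $\beta_{h+1}\sim\beta_h\ge2^{-h/2}$, and $\beta\in\ell^2$ is a bounded continuous function of $V_0\in\mathcal I$. We shall use the following standard consequence of the Littlewood--Paley decomposition:
\begin{equation}\label{LP}
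2^{hs}\|W_h\|_0+2^{h(s-k)}\|W_h\|_k\le\beta_h\ \text{ for all }h\quad\Longrightarrow\quad\Big\|\sum_{h'\le h<h''}W_h\Big\|_s^2\lesssim\sum_{h\ge h'}\beta_h^2 .
\end{equation}
In particular the $V_{0,h}$ are bounded in $\bH^s$ and converge to $V_0$ in $C^1$, uniformly on $\mathcal I$. After increasing $h_0$ they satisfy $a\ge3c_0/4$ and $|\eta|\le z_0/6$, and their values are close to $\mathcal K$. Let $V_h$ be the smooth solutions given by Proposition \ref{smooth}. Choose $B$, depending only on $\mathcal I$, so that $\cB\le B/2$ for each of them when $T=0$.

\subsection{The uniform time of existence}
Fix $h_1>h_0$. Suppose that the $V_h$ with $h_0\le h\le h_1$ exist on $[0,T']$, $T'\le1$, and satisfy $\cB\le B$ there. Constants below depend on $B$, but not on $h_1$ or $T'$. Propositions \ref{tame} and \ref{stab} and interpolation give, for $0\le m\le k$,
\begin{equation}\label{env}
\sup_t\|V_h\|_k+\|a_h\|_{H^{k-1}}\lesssim2^{h(k-s)}\beta_h,\qquad\sup_t\|V_{h+1}-V_h\|_m\lesssim2^{h(m-s)}\beta_h .
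\end{equation}
By \eqref{LP}, $\|V_h(t)\|_s\lesssim1$. Since $V_h$ is Lipschitz in time, for fixed $s'\in(3,s)$ we get
\begin{equation}\label{holder}
\|V_h(t)-V_h(0)\|_{s'}\lesssim t^{1-s'/s}.
\end{equation}

Next let $\la=2^h$, $\alpha=a_{h+1}-a_h$ and $0<\ve<\min(1,s-3)$. We claim that
\begin{equation}\label{Da}
\|\pa\alpha\|_{L^2([0,T'];L^\infty(\Gamma))}\lesssim\la^{3-s+\ve}.
\end{equation}
Suppose first that $T'\ge\la^{-1}$. Then on $[0,T']\times\Gamma$ the inequalities
\[
\|\pa^j\alpha\|_{L^2}\lesssim\la^j\big(\|\alpha\|_{L^2}+\la^{1-k}\|\alpha\|_{H^{k-1}}\big),\qquad j\le3,
\]
hold with uniform constants. By Lemma \ref{diffa} and \eqref{env}, the bracket is $O(\la^{1-s+\ve})$. Since $\Gamma$ is two-dimensional, $\|\pa\alpha\|_{L^\infty(\Gamma)}\lesssim\la\|\pa\alpha\|_{L^2(\Gamma)}+\la^{-1}\|\pa\alpha\|_{H^2(\Gamma)}$, and \eqref{Da} follows.

Suppose instead that $T'<\la^{-1}$. By the equations, $\pa a$ is affine in $\nabla^2V$, with coefficients that are smooth in $(t,y,V,\nabla V)$. By \eqref{env} we have $\|V_{h+1}-V_h\|_{C^j}\lesssim\la^{j+3/2-s}$ for $j\le2$, and $\|V_h\|_{C^2}\lesssim\la$. Hence $|\pa\alpha|\lesssim\la^{7/2-s}$, which again gives \eqref{Da}.

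Summing \eqref{Da} over $h$ yields $\int_0^{T'}\|Da_h\|_{L^\infty}\lesssim(T')^{1/2}$. Combined with \eqref{holder}, this shows that there is $T>0$, independent of $h_1$, such that if $T'\le T$ then $\cB\le3B/4$, $a_h\ge c_0/2$, $|\eta_h|\le z_0/5$, and $U_h$ stays in the unmodified region. By continuity in $T'$ and the continuation statement in Proposition \ref{smooth}, all the $V_h$ exist on $[0,T]$ and satisfy these bounds.

\subsection{Passage to the limit}
By \eqref{env} and \eqref{LP}, $V_h$ converges in $C([0,T];\bH^s)$ to a solution $V$, and
\begin{equation}\label{tail}
\sup_t\|V-V_h\|_s^2\lesssim\sum_{i\ge h}\beta_i^2 .
\end{equation}
This proves (1). For (2), apply Proposition \ref{stab} to $V'$ and $\bar V=V_h$, with $A$ and $F$ left unmodified also on the range of $V'$, and let $h\to\infty$.

For (3), let $V_0^n\to V_0$ in $\mathcal I$, so that $\beta^n\to\beta$ in $\ell^2$. For fixed $h$, Proposition \ref{stab} and \eqref{data} give $\limsup_n\sup_t\|V^n_h-V_h\|_0\lesssim2^{-hs}\beta_h$. Interpolating with \eqref{env} gives $\limsup_n\sup_t\|V_h^n-V_h\|_s\lesssim\beta_h$. By \eqref{tail},
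\[
\limsup_n\sup_t\|V^n-V\|_s^2\lesssim\sum_{i\ge h}\beta_i^2 ,
\]
and the right side tends to zero as $h\to\infty$. \qed

\section{Norm inflation below $H^3$}

We prove Theorem \ref{ill} and its Newtonian version. The construction has parameters $\delta,\tau\le1$ and $K\ge1$, which are fixed before the frequency $\la$ tends to infinity. Constants may depend on them and on $R$, unless we say otherwise. In this section the notation $O(\la^b)$, possibly with a weight, includes the statement that each derivative costs at most a factor $\la$.

\subsection{The static solution}
Choose $\Omega$ to coincide with $\{x^3<0\}$ near the origin, so that $y=(x^1,x^2)$ and $z=x^3$ there. Let $p^0$ be a small smooth function which is positive in $\Omega$ and equals $-z$ near $\Gamma$. Put $U^0=(p^0,0,S_0)$, $\eta^0=0$, and
\[
g=N^2(-dt^2+c_s^2\,dx^2),\qquad N=\exp\Big(-\int_0^{p^0}\frac{dp}{\rho+p}\Big),\qquad c_s=c_s(p^0,S_0).
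\]
In \eqref{sys} we then have $F_p=-v\cdot\nabla_x\log(\gamma\sqrt{|g|})$ and $F_v=-(\rho+p)\nabla\log N+O(|v|^2)$. There is no linear term in $F_v$ because $t\mapsto-t$ is an isometry. So $U^0$ is a solution, with $a=1$.

Let $h=\rho+p$ and $d=hc_s^2$, evaluated at $U^0$. Near the origin they are functions of $z$, with values $h_0,d_0$ at $z=0$. We have $A(U^0)=\operatorname{diag}(d^{-1},dI,1)$. At constant entropy, the linearization of \eqref{sys} is
\begin{equation}\label{lin}
L(q,w)=\big(d^{-1}\pa_tq+\div w+\beta(z)w^3,\ \ d\,\pa_tw+h\nabla(q/h)\big),
\end{equation}
with $\beta$ smooth. In the Newtonian case take $\rho=1+p$ and $\phi=-\log(1+p^0)$. Then the same formulas for $A$ and $L$ hold with $h=d=\rho$, and nothing else will be used.

Fix $r_0\le z_0/16$ such that this description is valid for $|x|\le4r_0$. Let $\tau\le r_0/2$ and $0\le t\le\tau$. Let $\chi_1$ be a cutoff equal to $1$ on $[-r_0,r_0]$ and supported in $[-2r_0,2r_0]$.

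\subsection{The focused sound wave}
Put $\theta(\xi)=\chi_1(\xi)\sin2\la\xi$ and
\[
\Psi=K(2\la)^{-7}\,\pa_z\,\frac{\theta(t+|x|)-\theta(t-|x|)}{|x|},\qquad\psi=(d_0\pa_t^2-\pa_z)\Psi .
\]
Both solve the flat wave equation and are supported in $|x|\le3r_0$. The quotient equals $(2\pi)^{-1}\int_{S^2}\theta'(t+\omega\cdot x)\,d\omega$. Using this form when $|x|\le1/\la$, we see that $\Psi=O(\la^{-5}\langle\la x\rangle^{-1})$. Since $\Psi$ is odd in $z$,
\begin{equation}\label{refl}
\psi=O(\la^{-4}\langle\la y\rangle^{-1}),\qquad(d_0\pa_t^2+\pa_z)\psi=(d_0^2\pa_t^4-\pa_z^2)\Psi=0\qquad\text{at }z=0 .
\end{equation}

Let $q=-h\,\pa_t(m\psi)$ and $w=(h/d)\nabla(m\psi)$, with $m=m(z)$ and $m(0)=1$. The second component of $L(q,w)$ vanishes. The first is a combination of $\psi$ and $\pa_z\psi$, and we choose $m$ to solve the linear ordinary differential equation which removes $\pa_z\psi$. Then $(q,w)=O(\la^{-2}\langle\la x\rangle^{-1})$ and $L(q,w)=O(\la^{-3}\langle\la x\rangle^{-1})$.

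Set $U^{\rm ac}=U^0+(q,w,0)$, and let $z=\eta^{\rm ac}$ be the zero set of $p^{\rm ac}$ near $\Gamma$. By \eqref{refl}, $\eta^{\rm ac}=O(\la^{-3}\langle\la y\rangle^{-1})$, and $\pa_tq-w^3=O(\la^{-4}\langle\la y\rangle^{-1})$ at $z=0$. The boundary error is
\[
r=-(a^{\rm ac})^{-1}\big(\pa_tq-w^3+w\cdot\nabla q\big)\big|_{z=\eta^{\rm ac}} .
\]
Hence the errors of this approximate solution satisfy
\[
f=O(\la^{-3}\langle\la x\rangle^{-1}),\qquad r=O(\la^{-3}\langle\la y\rangle^{-2}),\qquad\|\pa^if\|_{L^2}+\|\pa^ir\|_{L^2(\Gamma)}\lesssim\la^{i-4}.
\]
Moreover $\|V^{\rm ac}-V^0\|_i\lesssim\la^{i-3}$, and $V^{\rm ac}$ is bounded in $C^2$.

Let $j(X)=\sin|X|/|X|$. For $|x|\le r_0/2$ we have $\Psi=2K(2\la)^{-5}\cos(2\la t)\,(\pa_3j)(2\la x)$. There
\[
a^{\rm ac}=1+h_0d_0\,\pa_t^3\pa_z\Psi|_{z=0}+O(\la^{-2})=1-4K\la^{-1}b(\la y)\sin2\la t+O(\la^{-2}),
\]
where $b(Y)=-\frac14h_0d_0(\pa_3^2j)(2Y,0)$. Since $\pa_3^2j(0)=-1/3$, there are $b_*,Y_0>0$, independent of all the parameters, such that $b\ge b_*$ for $|Y|\le Y_0$.

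\subsubsection{The exact solution}
Lemma \ref{approxdata} gives smooth compatible data of constant entropy within $C_i\la^{i-4}$ of $V^{\rm ac}(0)$ in each $\bH^i$. Let $V^\la$ be the smooth solution with these data. As long as $V^\la-V^{\rm ac}$ is small in $\bH^3\cap C^2$, we have $\cB\lesssim1$. Propositions \ref{tame} and \ref{stab} then give
\[
\|V^\la\|_k\lesssim\la^{k-3}\quad\text{for every }k\ge4,\qquad\|V^\la-V^{\rm ac}\|_0\lesssim\la^{-4}.
\]
By interpolation $\|V^\la-V^{\rm ac}\|_i\lesssim\la^{i-4+1/8}$ for every $i$. So the difference tends to zero in $\bH^3\cap C^2$, and for large $\la$ the solution exists on $[0,\tau]$ with these bounds. In particular
\begin{equation}\label{small}
\sup_t\|V^\la-V^0\|_s\lesssim\la^{s-3}\to0 .
\end{equation}
The equations give the crude bounds $|\pa^iV^\la|\lesssim\la^i$ for spacetime derivatives. Interpolating also in $t$, we get $\sup_t\|\pa^i(V^\la-V^{\rm ac})\|_0\lesssim\la^{i-15/4}$ for all $i$.

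From now on use the coordinates $(t,y,Z)$, $Z=z-\eta^\la$, near the origin. By Sobolev's inequality and \eqref{refl},
\begin{equation}\label{back}
\begin{gathered}
U^\la-U^0(Z)=O(\la^{-2}),\qquad\eta^\la=O(\la^{-11/4}),\qquad(v^1,v^2)|_{Z=0}=O(\la^{-9/4}),\\
a=1-4K\la^{-1}b(\la y)\sin2\la t+O(\la^{-5/4}).
\end{gathered}
\end{equation}
Here and below $v$, $a$ and $D$ belong to $V^\la$. Extend $U^\la-U^0(Z)$ smoothly to $Z>0$ by Seeley's operator \cite{Se}, which preserves the first bound.

\subsection{The surface wave}
Let $\mu=d_0\la^2$. Fix a smooth $\alpha_0(Y)\ge0$ of integral $1$, supported in $|Y|\le Y_0/2$. Solve the linear system
\begin{equation}\label{amp}
\pa_t\alpha_\pm\mp(2d_0)^{-1}\pa_{Y_1}\alpha_\pm=Kb\,\alpha_\mp,\qquad\alpha_\pm|_{t=0}=\alpha_0 .
\end{equation}
Assume $\tau\le d_0Y_0$. Then $\alpha_\pm$ are supported in $|Y|\le Y_0$, where $b\ge b_*$. They are therefore nonnegative, and
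\begin{equation}\label{growth}
\frac12\int(\alpha_++\alpha_-)(\tau,Y)\,dY\ge e^{Kb_*\tau}.
\end{equation}
Define
\[
\alpha(t,y)=\sum_\pm\alpha_\pm(t,\la y)\,e^{\pm i\la t}\Big(1\pm\frac{3iK}{4\la}\,b(\la y)\,e^{\pm2i\la t}\Big).
\]
By the formula for $a$ in \eqref{back},
\begin{equation}\label{mathieu}
\la^{-2}\pa_t(a^{-1}\pa_t\alpha)+\alpha-i\mu^{-1}\pa_{y_1}\alpha=O(\la^{-5/4}).
\end{equation}
Indeed, the terms of order $1$ cancel. At order $\la^{-1}$, the coefficient of $e^{\pm i\la t}$ is
\[
\pm2i\pa_t\alpha_\pm-id_0^{-1}\pa_{Y_1}\alpha_\pm\mp2iKb\,\alpha_\mp,
\]
which vanishes by \eqref{amp}. The coefficient of $e^{\pm3i\la t}$ is $\mp6iKb\,\alpha_\pm\pm6iKb\,\alpha_\pm=0$.

Let $\cS^c$ be the class of functions on $Z\le1/\mu$ which are supported in $|y|\le Y_0/\la$, $Z\ge-r_0$, and satisfy
\[
|\pa_t^i\pa_{y,Z}^l\varphi|\lesssim\la^{c+i}\mu^l\langle\mu Z\rangle^{-n}\qquad\text{for all }i,l,n .
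\]
We use the same symbol for their boundary values. An element of $\cS^c$ has $L^2$ norm $\lesssim\la^{c-2}$ in the interior and $\lesssim\la^{c-1}$ on the boundary. Multiplication by $Z$ and the operator $\int_{-\infty}^Z$ map $\cS^c$ to $\cS^{c-2}$. Let $\nabla'=(\pa_y,\pa_Z)$ and $A_0=\operatorname{diag}(d_0^{-1},d_0I,1)$. By \eqref{back}, and since $DZ=0$ at $Z=0$,
\begin{equation}\label{maps}
D-\pa_t:\cS^c\to\cS^{c-1/4},\qquad\nabla-\nabla':\cS^c\to\cS^{c+1/4},\qquad A(U^\la)-A_0:\cS^c\to\cS^{c-2}.
\end{equation}

\subsubsection{The error in the interior}
We now reuse the letters $q,w$ and put
\[
\varphi=\mu^{-1}\chi_1(2Z)\operatorname{Re}\big[e^{\mu(Z+iy_1)}(\alpha-iZ\pa_{y_1}\alpha)\big]\in\cS^{-2},\qquad q=-d_0\pa_t\varphi\in\cS^{-1},\qquad w=\nabla'\varphi\in\cS^0 .
\]
Since $(\pa_Z+i\pa_{y_1})(\alpha-iZ\pa_{y_1}\alpha)=Z\pa_{y_1}^2\alpha$, we have $\nabla'\cdot w\in\cS^0$. Also $d_0\pa_tw+\nabla'q=0$.

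Let $L^\la$ be the linearization of \eqref{sys} at $U^\la$. Its zeroth order coefficients differ from those in \eqref{lin} by $O(\la^{-1})$. By \eqref{maps}, the velocity components of $L^\la(q,w,0)$ lie in $\cS^{-1/4}$, and its pressure component $f_1$ lies in $\cS^{1/4}$. The entropy component is zero. Add to $w^3$ the corrector $-\int_{-\infty}^Zf_1\in\cS^{-7/4}$. This cancels $f_1$, and its other contributions lie in $\cS^{-3/4}$. The corrected $W=(q,w,0)$ thus satisfies $L^\la W\in\cS^{-1/4}$.

Set
\[
\bar U=U^\la+\ve W,\qquad\ve=\delta\la^{2-2s}\le\la^{-3},
\]
and let $Z=\zeta$ be the zero set of $\bar p$, so that $\bar\eta=\eta^\la+\zeta$. By the implicit function theorem,
\begin{equation}\label{zeta}
\zeta\in\ve\,q|_{Z=0}/a+\ve^2\cS^0\subset\ve\,\cS^{-1}.
\end{equation}
The terms of \eqref{sys} which are nonlinear in $W$ lie in $\ve^2\cS^2\subset\ve\cS^{-1}$. The error of the extension of $U^\la$ vanishes to infinite order at $Z=0$. In the region $0<Z<\zeta\lesssim\la^{-4}$ it is therefore smaller than any power of $\la$, together with its derivatives. Apart from this term, the interior error of $\bar V$ lies in $\ve\cS^{-1/4}$.

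\subsubsection{The error at the boundary}
We have
\[
r=\big(DZ+\ve\,w\cdot\nabla Z-D\zeta-\ve\,w\cdot\nabla\zeta\big)\big|_{Z=\zeta}.
\]
The first and last terms lie in $\ve\cS^{-2}$. The second equals $\ve\pa_Z\varphi|_{Z=0}$ modulo $\ve\cS^{-7/4}$. By \eqref{maps} and \eqref{zeta}, the third equals $\ve d_0\pa_t(a^{-1}\pa_t\varphi)|_{Z=0}$ modulo $\ve\cS^{-5/4}$. The sum of these two main terms is $\ve$ times the real part of $e^{i\mu y_1}$ times the left side of \eqref{mathieu}. Hence $r\in\ve\cS^{-5/4}$. Altogether
\begin{equation}\label{errors}
\|\pa^if\|_{L^2}+\|\pa^ir\|_{L^2(\Gamma)}\lesssim\ve\la^{-9/4}\mu^i\le\la^{-2s-1/4}\mu^i .
\end{equation}
Because $\ve\mu^{3/2}\lesssim1$ and $\bar a-a\in\ve\cS^1$, the approximate solution $\bar V$ satisfies the hypotheses of Proposition \ref{stab} uniformly in $\la$.

\subsection{The proof of Theorem \ref{ill}}
By \eqref{errors} and Lemma \ref{approxdata} at frequency $\mu$, there are smooth compatible data $V_0$ of constant entropy with $\|V_0-\bar V(0)\|_i\lesssim\la^{-2s-1/4}\mu^i$. In particular $\|V_0-\bar V(0)\|_s\to0$.

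At $t=0$ we have $\alpha_+=\alpha_-$. So at that time $q\in\cS^{-2}$, $\zeta\in\ve\cS^{-2}$, and
\[
w\in2\alpha_0(\la y)\chi_1(2Z)e^{\mu Z}(-\sin\mu y_1,0,\cos\mu y_1)+\cS^{-1}.
\]
The leading term does not depend on $K$. With \eqref{small} we get
\begin{equation}\label{init}
\|V_0-V^0\|_s\le C_1\delta+o(1),
\end{equation}
where $C_1$ is independent of $\delta,\tau,K,R$.

Suppose that $V$ is a solution on $[0,\tau]$ with data $V_0$ and $\sup_t\|V\|_s\le R$. Since $s>5/2$, its Lipschitz norm is bounded as long as it stays uniformly close to $V^0$. During that time Proposition \ref{stab} gives
\begin{equation}\label{close}
\|V-\bar V\|_0\lesssim\la^{-2s-1/4}.
\end{equation}
By interpolation $V-\bar V\to0$ uniformly. So for large $\la$, \eqref{close} holds on all of $[0,\tau]$.

Let $\la\to\infty$ with $\la\tau\in\pi/2+2\pi\mathbb N$. By \eqref{zeta},
\[
\zeta(\tau)\in\ve\la^{-1}(\alpha_++\alpha_-)(\tau,\la y)\cos\mu y_1+\ve\cS^{-2}.
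\]
Let $\Xi=\chi_2(\la y)\cos\mu y_1$, where $\chi_2$ is a fixed cutoff equal to $1$ for $|Y|\le Y_0$. Then $\|\Xi\|_{L^2}\le C_2\la^{-1}$ and $\|\Xi\|_{H^{-s}}\le C_2\la^{-1-2s}$, with $C_2$ independent of the parameters. Write $\eta=\zeta+\eta^\la+(\eta-\bar\eta)$, and use \eqref{growth}, \eqref{small} and \eqref{close} for the three terms. We find
\[
C_2\|\eta(\tau)\|_{H^s}\ge\la^{1+2s}\int_\Gamma\eta(\tau)\,\Xi\,dy\ge\delta e^{Kb_*\tau}-o(1).
\]
Choose $\tau\le1/R$ and $\delta<1/(C_1R)$. Then choose $K$ with $\delta e^{Kb_*\tau}>C_2R$, and finally take $\la$ large. By \eqref{init}, $\|V_0-V^0\|_s\le1/R$, while $\|V(\tau)\|_s>R$. This contradiction proves Theorem \ref{ill} and completes the proof of Theorem \ref{newt}. \qed

\appendix

\section{Existence for smooth data}

\begin{prop}\label{smooth}
Smooth compatible data with $a>0$ and $|\eta|<z_0/4$ have a smooth solution for a short time. A smooth solution on $[0,T_*)$, $T_*\le1$, extends past $T_*$ if $\cB$ stays bounded and $\sup|\eta|<z_0/4$.
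\end{prop}

No control of the lifespan is needed here, so we can use the Nash--Moser theorem in Lagrangian coordinates, as Lindblad \cite{Li} did for Newtonian liquids.

\subsection{The linear problem}
Let $O$ be a smooth bounded domain with outer normal $n$. Let $|\cdot|_m$ be the $C^m$ norm on $[0,T]\times\overline O$ or on its lateral boundary. Call a smooth function \emph{flat} if it vanishes to infinite order at $t=0$. In $W=(q,w,\sigma)$ we now allow $\sigma$ to be a vector.

\begin{lemma}\label{linear}
Let $c=(M,N,b,b')$ be smooth, with $M$ symmetric positive definite and $b>0$. For each flat $G$ there is a unique flat $W$ such that
\[
M\pa_tW+\cL W+NW=G\ \text{ in }O,\qquad b\,\pa_tq-w\cdot n+b'q=0\ \text{ on }\pa O .
\]
It satisfies $|W|_m\le C_m\big(|G|_{m+2}+|c|_{m+3}|G|_0\big)$, where $C_m$ depends on $c$ only through $|c|_1$ and lower bounds for $M$ and $b$.
\end{lemma}
\begin{proof}
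\emph{Existence.} The operator $\mathsf d:(q,q|_{\pa O})\mapsto\nabla q$, $q\in H^1$, is closed and densely defined on $L^2(O)\times L^2(\pa O)$. Its adjoint is $\mathsf d^*w=(-\div w,w\cdot n)$. Treat $q|_{\pa O}$ as an additional unknown. The problem then reads
\[
\mathcal M\pa_tW+\mathcal AW+\mathcal NW=G,\qquad \mathcal A=\begin{pmatrix}0&-\mathsf d^*\\ \mathsf d&0\end{pmatrix}\oplus0 ,
\]
where $\mathcal A$ is skew-adjoint and independent of $t$, while $\mathcal M>0$ and $\mathcal N$ are smooth families of bounded operators. Replace $\mathcal A$ by its spectral truncations. The energy estimate bounds all time derivatives of the resulting solutions uniformly. A weak limit is a solution which is smooth in $t$ with values in the domain of $\mathcal A$, and vanishes to infinite order at $t=0$. The energy estimate also gives uniqueness.

\emph{Regularity.} Suppose $W\in C^\infty_tH^m$. The equations give $q\in C^\infty_tH^{m+1}$, $\div w\in C_t^\infty H^m$ and $w\cdot n\in C^\infty_tH^{m+1/2}(\pa O)$. Put $W'=(w,\sigma)$ and $\varphi=\int_0^tq$. Integrating the last equations in time gives
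\[
M'W'+(\nabla\varphi,0)=H,\qquad H=H_0+\int_0^tN'W'\,dt' ,
\]
where $M'>0$ is a block of $M$, $N'$ is smooth, and $H_0\in C^\infty_tH^{m+1}$. Given $H$, $\div w$ and $w\cdot n$, this is an elliptic conormal problem for $\varphi$. Solving it, we get $W'=K(t)H+W'_1$. Here $W_1'\in C^\infty_tH^{m+1}$, and $K(t)$ is a smooth family of operators bounded on every $H^j$, $j\ge0$. The resulting Volterra equation for $W'$ is uniquely solvable both in $L^2$ and in $H^{m+1}$. Hence $W\in C^\infty_tH^{m+1}$, and by induction $W$ is smooth.

\emph{The estimate.} Let $T^I$ denote products of the smooth fields $\pa_t$, $\chi T_i$, $(1-\chi)\pa_\mu$ associated with a collar of $\pa O$. Put
\[
n_m(t)=\sum_{j\le m}\|\pa^jW\|_{L^2(O)}+\sum_{|I|\le m}\|T^Iq\|_{L^2(\pa O)} .
\]
Estimate $T^IW$, $|I|\le m$, with the energy $\int_OMW\cdot W+\int_{\pa O}bq^2$. Estimate $\pa^{m-1}\omega$, where $\omega$ is formed with $M$ and $W$, by integrating its equation in time. The terms in which derivatives fall on $n$ contain at most $m-1$ derivatives of $w$, and the trace theorem applies to them. So all source terms are bounded in $L^2$ by a multiple of $|G|_m+\sum_{j\le m}(1+|c|_{m+1-j})n_j$. The algebraic argument of Lemma \ref{pointwise}, with $D=\pa_t$, recovers $\pa^mW$. Gr\"onwall's inequality gives
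\[
\sup n_m\lesssim|G|_m+\sum_{j<m}(1+|c|_{m+1-j})\sup n_j .
\]
Induction and interpolation yield $\sup n_m\lesssim|G|_m+|c|_{m+1}|G|_0$. Sobolev's inequality completes the proof.
\end{proof}

\subsection{The nonlinear problem}
We use the following form of the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. Let $P$ be a smooth tame map from an open subset of a tame Fr\'echet space into a tame Fr\'echet space. If $P'(W)$ is invertible for each $W$, and $(W,G)\mapsto P'(W)^{-1}G$ is continuous and tame, then $P$ is locally invertible.

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $O=\Omega_0$. Extend $U_0$ smoothly to $\R^3$, constant near infinity. The symmetric hyperbolic system \eqref{sys} has a smooth solution on $[0,T]\times\R^3$ with these data, for some $T>0$ \cite{Ka}. Express it in Lagrangian coordinates on $[0,T]\times\overline O$. By compatibility, the boundary value of its pressure is flat. Subtract a flat extension of this boundary value from the pressure, and call the result $U^*$.

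Let $E'$ be the space of flat $\R^5$-valued functions, and $E$ the subspace whose first component vanishes on $\pa O$. Both are tame, being tame direct summands of a space of smooth functions on a torus. To see this, extend by zero to $t<0$ and by Seeley's operators across the other faces. For a left inverse, restrict, subtract a Seeley extension of the part in $t\le0$, and for $E$ subtract also an extension of the boundary value.

For small $\widehat W\in E$, put $\widehat U=U^*+\widehat W$ and $x(t,y)=y+\int_0^t\widehat v\,dt'$, $y\in O$. Define $U$ by $U\circ x=\widehat U$, and let
\[
P(\widehat W)=\mathcal R\circ x,\qquad\mathcal R=ADU+\cL U-F .
\]
If $T$ is small, then $x(t,\cdot)$ is a diffeomorphism and the Taylor sign condition holds. The conditions \eqref{bc} hold by construction, and $P$ is a smooth tame map into $E'$.

For a variation $\dot W\in E$ let $\xi=\dot x$, and introduce Alinhac's good unknown \cite{Al} $W=(q,w,\sigma)=\dot W-\xi\cdot\nabla U$. The equation $P'(\widehat W)\dot W=G$ becomes
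\[
ADW+\cL W+N_0W+\xi\cdot\nabla\mathcal R=G,\qquad D\xi=w+\xi\cdot\nabla v,
\]
with a smooth matrix $N_0$. The boundary condition is $e:=q+\xi\cdot\nabla p=0$. Both $p$ and $Dp$ vanish on the boundary, so $\nabla Dp=\beta\nabla p$ there for a smooth function $\beta$. Hence
\[
De-\beta e=Dq+w\cdot\nabla p-\beta q .
\]
For flat functions, the boundary condition is thus equivalent to $Dq+w\cdot\nabla p=\beta q$.

Now adjoin $\xi$ to $\sigma$, and make the Piola substitution $w=J^{-1}(\pa x/\pa y)\widetilde w$, where $J=\det\pa x/\pa y$. Then $J\div_xw=\div_y\widetilde w$ and $(\pa x/\pa y)^T\nabla_xq=\nabla_yq$. Multiply the velocity equations by $(\pa x/\pa y)^T$ and the others by $J$. We obtain the problem of Lemma \ref{linear}, with $b=J/|\nabla_yp|$. So $P'$ is invertible with tame bounds. These bounds, compactness and uniqueness show that the inverse is continuous.

The range of $P$ therefore contains a neighborhood of $P(0)$. Since $P(0)$ is flat, it is a limit in $E'$ of functions vanishing near $t=0$. A preimage of one of these is a solution for a short time, during which its boundary remains a graph over $\Gamma$.

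For the second statement, Proposition \ref{tame} and the equations bound all derivatives on $[0,T_*)$. So $V(T_*)$ exists and is smooth and compatible, and we can solve again from time $T_*$. The two solutions join smoothly, since the equations determine all time derivatives at $T_*$.
\end{proof}

\section{Construction of compatible data}

Compatibility conditions are restored in \cite{RM} for linear problems, and in \cite{LZ} for liquids by elliptic corrections. We use explicit boundary layers.

Here $\cC_0(V)$ is the trace of $p$. For $j\ge1$, $\cC_j(V)$ is the trace at $z=0$ of a sum of terms
\[
f(x,V,\nabla V)\nabla^{i_1}V\cdots\nabla^{i_n}V,\qquad i_l\ge2,\quad\textstyle\sum(i_l-1)\le j-1 .
\]
By the Sobolev product rule, $\cC_j:\bH^s\to L^2(\Gamma)$ is continuous if $s>5/2$ and $j<s-1/2$.

Say that $V$ has \emph{frequency} $\la\ge1$ if $\|V\|_{C^{i+1}}\lesssim_i\la^i$ for all $i\ge0$. If $V$ and $V'$ have frequency $\la$, the Leibniz rule and the trace inequality $\|\cdot\|^2_{H^m(\Gamma)}\lesssim\|\cdot\|_{H^m}\|\cdot\|_{H^{m+1}}$ show that
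\begin{equation}\label{Cdiff}
\|V-V'\|_m\lesssim\ve\la^m\ \ \forall m\quad\Longrightarrow\quad\|\cC_j(V)-\cC_j(V')\|_{H^m(\Gamma)}\lesssim\ve\la^{m+j+1/2}\ \ \forall m,j .
\end{equation}

\begin{lemma}\label{correct}
Let $V$ have frequency $\la$ and let $\ve\lesssim\la^{-5/2}$. Suppose that $\|\cC_j(V)\|_{H^m}\lesssim\ve\la^{m+j+1/2}$ for all $m,j$. Then there is a smooth compatible $V'$, with the same boundary and entropy, such that $\|V'-V\|_m\lesssim\ve\la^m$ for all $m$.
\end{lemma}
\begin{proof}
Let $\cL(\xi)$ be the symbol of $\cL$, and $e_p$ the unit vector of the pressure component. The principal part of $D^jU$ is $(-A^{-1}\cL)^jU$. Hence $\cC_j(V)$ is the sum of
\[
l_j\,\pa_z^j\tU,\qquad l_j=e_p^T\big(-A^{-1}\cL(\nabla Z)\big)^j,
\]
and terms with fewer $z$ derivatives of $\tU$. The matrix $A^{-1}\cL(\nabla Z)$ is self-adjoint with respect to $A$, hence diagonalizable. Also $l_1\ne0$, because $(A^{-1}e_p)_p>0$. It follows that $|l_j|\gtrsim_j1$ for all $j$. The entropy entry of $l_j$ is zero.

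For $j=0,1,\dots$ in turn, add to $\tU$ the function
\[
\theta_j=-\frac{z^j}{j!}\,\chi(L_j\la z)\,\frac{l_j^T}{|l_j|^2}\,\cC_j ,
\]
where $l_j$ and $\cC_j$ are computed from the current state and $L_j\ge1$. This makes $\cC_j$ vanish and does not change $\cC_i$ for $i<j$. We have $\|\theta_j\|_{H^m}\le C_{j,m}L_j^{m-j-1/2}\ve\la^m$. Choose $L_j$, independent of $\la$ and $\ve$, so that this is at most $2^{-j}\ve\la^m$ for $m\le j$.

Since $\|\theta_j\|_{C^{i+1}}\lesssim\ve\la^{i+5/2}$, the new state has frequency $\la$. By \eqref{Cdiff} it again satisfies the hypothesis, so the process continues. The series $\sum\theta_j$ converges in every $H^m$, with the required bound.
\end{proof}

\begin{prop}\label{reg}
The data $V_0\in\mathcal I$ have smooth compatible approximations $V_{0,h}$, $h\ge h_0$, satisfying \eqref{data}, with $\beta$ as described there. The index $h_0$ and the constants are uniform on $\mathcal I$.
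\end{prop}
\begin{proof}
Let $V^\flat_h$ be obtained by cutting off $\eta_0$, and a fixed linear extension of $\tU_0$ to $\R^3$, to frequencies at most $2^h$. Take $h_0$ so large that $|\eta_h^\flat|\le z_0/6$ for $h\ge h_0$. Fix $0<\delta<\operatorname{dist}(s,\mathbb N+\frac12)$ and put
\[
\beta_h=2^{-\delta h}+\sum_{i\ge0}2^{-\delta|h-i|}\|V^\flat_{i+1}-V_i^\flat\|_s .
\]
This sequence has the stated properties, and $\beta_i\le2^{\delta|h-i|}\beta_h$. The state $V_h^\flat$ has frequency $2^h$ and satisfies \eqref{data}. Moreover $\|V^\flat_{h+1}-V_h^\flat\|_m\lesssim2^{h(m-s)}\beta_h$ for all $m$. By \eqref{Cdiff},
\[
\|\cC_j(V^\flat_{h+1})-\cC_j(V_h^\flat)\|_{H^m}\lesssim2^{h(m+j+1/2-s)}\beta_h .
\]
If $m+j+1/2>s$, sum this from $h_0$ to $h$. If $m+j+1/2<s$, sum it from $h$ to infinity and use $\cC_j(V_0)=0$. In both cases $\|\cC_j(V_h^\flat)\|_{H^m}\lesssim2^{h(m+j+1/2-s)}\beta_h$. Now apply Lemma \ref{correct} with $\la=2^h$ and $\ve=2^{-hs}\beta_h$.
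\end{proof}

\begin{lemma}\label{approxdata}
Let $\bar V$ be an approximate solution whose spacetime $C^{i+1}$ norms are $\lesssim\la^i$ for all $i\ge0$. Suppose that $\ve\lesssim\la^{-5/2}$, and that at $t=0$ its errors satisfy $\|\pa^if\|_{L^2}+\|\pa^ir\|_{L^2(\Gamma)}\lesssim\ve\la^i$ for all $i$. Then there are smooth compatible data $V'$, with the same boundary and entropy as $\bar V(0)$, such that $\|V'-\bar V(0)\|_m\lesssim\ve\la^m$ for all $m$.
\end{lemma}
\begin{proof}
We have $\bar D\bar U=A^{-1}(F-\cL\bar U+f)$. By induction, $\bar D^j\bar p$ differs from the expression defining $\cC_j(\bar V)$ by a sum of terms $O(\la^{j-1-i})\,\pa^if$ with $i<j$. Each further derivative of a coefficient costs a factor $\la$.

The field $\bar D-r\pa_z$ is tangent to $\bar\Lambda$, so $(\bar D-r\pa_z)^j\bar p=0$ there. Hence on $\bar\Lambda$ the function $\bar D^j\bar p$ is a sum of terms $O(\la^{j-1-i})\,\pa^ir$ with $i<j$. The trace inequality now gives $\|\cC_j(\bar V(0))\|_{H^m}\lesssim\ve\la^{m+j}$, and Lemma \ref{correct} applies.
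\end{proof}

\end{document}
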